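\documentclass[a4paper]{amsart}

\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\hdim}{dim_{\mathsf{H}}}
\DeclareMathOperator{\pdim}{dim_{\mathsf{P}}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\hess}{\mathsf{H}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Are entire curves much bigger than their arcs?}
\author{Claude}
\date{Autonomous unpublished manuscript}
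\keywords{Hausdorff dimension, packing dimension, union of curves, line segment extension, Kakeya Conjecture, quaternionic Monge--Amp\`ere equation.}
\subjclass[2020]{28A78, 30D20, 32W20}

\begin{abstract}
Keleti conjectured that prolonging line segments in $\R^n$ to full lines never changes the Hausdorff dimension of their union. We prove the same statement, for both Hausdorff and packing dimension and in every $\R^n$, for all curves parametrized by quotients of entire functions of hyper-order zero. These include rational curves, ovals of elliptic curves, helices and graphs of entire functions of finite order. For Hausdorff dimension the growth condition is optimal: the statement fails for every positive hyper-order, already in the plane.
\end{abstract}

\maketitle

\section{Introduction}

Take any collection of analytic arcs in $\R^n$ and continue each of them analytically. Can the dimension of the union grow? For line segments and Hausdorff dimension the negative answer is the Line Segment Extension Conjecture of Keleti \cite{Ke}. He proved it when the union of the lines has dimension at most two, and he showed that it implies the Kakeya Conjecture for upper Minkowski dimension. He also constructed rectifiable curves for which the analogous statement is false.

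Keleti and M\'ath\'e \cite{KM} proved that the Kakeya Conjecture in $\R^n$ implies the Line Segment Extension Conjecture in $\R^n$. So the case $n=3$ follows from the theorem of Wang and Zahl \cite{WZ}. The case of every $n$ follows from the recent manuscript of OpenAI \cite{OA} on local smoothing, which implies the Kakeya maximal conjecture. The packing dimension version in the plane is due to Bushling and Fiedler \cite{BF}. As for curves, Zahl \cite{Za} obtained sharp bounds for unions of smooth plane curves that have tangencies of bounded order. Nadjimzadah \cite{Na} showed how to lift polynomial curves to lines in a higher dimensional space, and this lift is combined with \cite{OA} in \cite{CK}. In this way one can also reduce the extension problem for curves of bounded degree to the Kakeya maximal estimate.

We consider transcendental curves, with no bound on the order of tangency, and we find the exact rate of growth at which extension starts to increase Hausdorff dimension.

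Let $g=(g_0,\dots,g_n)$ be an $(n+1)$-tuple of entire functions that are real on $\R$, with $g_0\not\equiv0$, and put $M_g(r)=\max_{|t|\le r}|g(t)|$. The \emph{hyper-order} of $g$ is
\[
\limsup_{r\to\infty}\frac{\log^+\log^+\log^+M_g(r)}{\log r}.
\]
If it is at most $\sigma$, we call $\gamma=(g_1/g_0,\dots,g_n/g_0)$ an \emph{entire curve of hyper-order at most $\sigma$}. The \emph{full curve} is the set of values of $\gamma$ at those real numbers that are not poles. An \emph{arc} is the image of a nondegenerate interval. Functions of finite order have hyper-order zero. Hence so do lines, conics, rational curves, connected components of smooth real projective curves of genus one, helices, and orbits of one-parameter linear groups.

\begin{theorem}\label{t:main}
Let $A\subset\R^n$ be a union of arcs of entire curves of hyper-order zero, and let $B$ be the union of the full curves. Then
\[
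\hdim A=\hdim B\qquad\text{and}\qquad\pdim A=\pdim B.
\]
\end{theorem}

No measurability is assumed, and the curves need not belong to a finite dimensional family. Theorem~\ref{t:main} is the case $\sigma=0$ of the first part of the next result. The second part shows that for Hausdorff dimension both the threshold $\sigma=0$ and the linear dependence on small $\sigma$ are best possible.

\begin{theorem}\label{t:sharp}
\begin{itemize}
\item[(i)] Let $A\subset\R^n$, and let $B$ be a union of entire curves $\gamma$ of hyper-order at most $\sigma$ such that each $\gamma^{-1}(A)\subset\R$ has positive outer measure. Then
\[
\hdim B\le\hdim A+C_n\sigma\qquad\text{and}\qquad \pdim B\le\pdim A+C_n\sigma,
\]
where $C_n$ depends only on $n$.
\item[(ii)] For every $\sigma>0$ there is a collection of real entire functions of hyper-order at most $\sigma$ such that the union of their graphs has nonempty interior in $\R^2$, while the union of their graphs over $[0,1]$ has Hausdorff dimension at most $2-\frac{\sigma}{4+\sigma}$.
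\end{itemize}
\end{theorem}

At scale $\de$ we approximate the curves by polynomials and lift these to lines, as in \cite{Na}. The lines then live in a space whose dimension is almost $\log(1/\de)$. A Kakeya estimate with an unspecified dependence on the dimension is of no use here, and even a loss of one factor $\log(1/\de)$ per dimension would be too large for helices. So we prove the estimate that we need directly. We show that an energy attached to the quaternionic Monge--Amp\`ere equation is superharmonic when mass moves along lines (Lemma~\ref{l:super}). We apply this on two time scales, which brings the loss per dimension down to a power of $\log\log(1/\de)$.

The idea of using the determinant of the quaternionic Hessian in this circle of problems comes from OpenAI's proof \cite{OA}, which is presented by X.~Wang in \cite{Wa}. We have not compared the two arguments in detail, and we claim no priority for Lemma~\ref{l:super} or for its consequences for curves of bounded degree. No result of \cite{OA}, and no other Kakeya theorem, is used below. Apart from textbook facts we rely only on an existence theorem of Alesker \cite{Al}. The comparison principle, capacity and energy that we use are modelled on their complex versions \cite{BT,BBGZ}.

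Section~\ref{proofs} contains the proof of Theorem~\ref{t:sharp}(i). The construction for part (ii) and some open problems are in Section~\ref{examples}.

\section{Proof of the results}\label{proofs}

\begin{notation}
We write $\omega_l$ for the volume of the unit ball of $\R^l$. Let $e_0=1,e_1,e_2,e_3$ be the standard basis of the quaternions $\Hq$. We identify $\Hq^k$ with $\R^{4k}$, with its Euclidean inner product. For $z\in\Hq^k$ let $\re z\in\R^k$ be its real part and $z^\perp\in\R^ke_2+\R^ke_3$ its last two components.

For a real symmetric $4k\times4k$ matrix $S$ define the symmetric matrix $S^\natural$ by
\[
\ip{S^\natural b}{b}=\frac18\sum_{\alpha=0}^3\ip{S(be_\alpha)}{be_\alpha}.
\]
It commutes with right multiplication by quaternions, so its eigenvalues come in groups of four. By $\det S^\natural$ we mean the product of $k$ eigenvalues, one from each group (the Moore determinant), while $\tr$ is the ordinary real trace. For a smooth real function $u$ put $\hess u=(D^2u)^\natural$. Thus $\hess|z|^2=\Id$, and the Laplacian of $q\mapsto u(a+bq)$ equals $8\ip{\hess u(a+bq)b}{b}$. We call $u$ \emph{psh} if $\hess u\ge0$. The measure $\det\hess u\,dz$ is invariant under changes of variables given by real $k\times k$ matrices of determinant one.
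\end{notation}

We will use one explicit psh function. Let $Q(z)=\sum_{l=1}^k\dist(z_l,P_l)^2$, where each $P_l$ is a two-dimensional real subspace of $\Hq$. Then $\hess Q=\frac12\Id$ and $|\nabla Q|^2=4Q$. Hence for $\rho>0$
\begin{equation}\label{e:log}
\hess\log(Q+\rho)=\frac1{2(Q+\rho)}\Bigl(\Id-\frac{Q}{Q+\rho}\,\Pi_z\Bigr)\ge0,
\end{equation}
where $\Pi_z$ is the orthogonal projection to $\nabla Q(z)\Hq$.

\begin{lemma}\label{l:comp}
Let $u,v$ be smooth psh functions on the closure of a bounded open set $D\subset\Hq^k$.
\begin{itemize}
\item[(i)] If $\Lambda=\hess u>0$, then the columns of $M=(\det\Lambda)\Lambda^{-1}$ are divergence free, and the derivative of $\det\hess$ at $u$ in the direction $\phi$ is $L\phi=\frac18\dv(M\nabla\phi)$.
\item[(ii)] If $v\ge u$ on $\partial D$, then $\int_{\{v<u\}}\det\hess u\le\int_{\{v<u\}}\det\hess v$.
\item[(iii)] If $u=v$ near $\partial D$, then $\int_D\det\hess u=\int_D\det\hess v$.
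\item[(iv)] If $v\le u$ on $\partial D$ and $\det\hess v\ge\det\hess u$, then $v\le u$ in $D$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The derivative is $\frac14\det\Lambda\cdot\tr(\Lambda^{-1}\hess\phi)=\frac18\tr(MD^2\phi)$, so it is enough to prove the first claim. Let $\epsilon_a$ run over the standard basis of $\R^{4k}$. Then
\[
\sum_a\partial_a(M\epsilon_a)=\det\Lambda\sum_a\Bigl(\tfrac14\tr(\Lambda^{-1}\partial_a\Lambda)\Lambda^{-1}\epsilon_a-\Lambda^{-1}(\partial_a\Lambda)\Lambda^{-1}\epsilon_a\Bigr).
\]
For fixed $\Lambda$ this is linear in the symmetric tensor $D^3u$, so we may assume that $D^3u=\xi\otimes\xi\otimes\xi$. Then $\partial_a\Lambda=\frac{\xi_a}8\sum_\alpha(\xi e_\alpha)(\xi e_\alpha)^T$. Since $\ip{\Lambda^{-1}\xi}{\xi e_\alpha}=0$ for $\alpha\ne0$, both terms add up to $\frac18\ip{\Lambda^{-1}\xi}{\xi}\Lambda^{-1}\xi$, and they cancel.

(ii), (iii) By adding $\eps|z|^2$ to both functions and letting $\eps\to0$ we may assume that both Hessians are positive. Put $\phi=u-v$. By (i),
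\[
\det\hess u-\det\hess v=\tfrac18\dv(\overline M\nabla\phi),
\]
where $\overline M>0$ is the average of $M$ along the segment from $v$ to $u$. This gives (iii). For (ii), multiply by $\chi(\phi)$, where $\chi$ is smooth, nondecreasing and zero near $(-\infty,0]$. The integral of the product is $-\frac18\int\chi'(\phi)\ip{\overline M\nabla\phi}{\nabla\phi}\le0$. Now let $\chi$ increase to the indicator of $(0,\infty)$.

(iv) For $\eps>0$ the function $v+\eps|z|^2-u$ has no interior maximum, because there we would have $\hess v+\eps\Id\le\hess u$. Let $\eps\to0$.
\end{proof}

\begin{theorem}[Alesker \cite{Al}]\label{t:al}
Let $\Omega\subset\Hq^k$ be a ball and let $F\in C^\infty(\overline\Omega)$ be strictly positive. Then there is a unique psh function $u_F\in C^\infty(\overline\Omega)$ with $\det\hess u_F=F$ in $\Omega$ and $u_F=0$ on $\partial\Omega$.
\end{theorem}

Let $\Omega=B(0,R)$ and let $0\le f\in C_c^\infty(\Omega)$. For $0<\eps'<\eps$, Lemma~\ref{l:comp}(iv) gives
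\[
u_{f+\eps'}+\eps^{1/k}(|z|^2-R^2)\le u_{f+\eps}\le u_{f+\eps'}\le0.
\]
So $u_{f+\eps}$ increases to a limit $u_f\le0$ as $\eps\downarrow0$, uniformly in $z$ and $f$. The \emph{energy} of $f$ is
\[
I(f)=\int(-u_f)f.
\]
A \emph{barrier} is a smooth psh function $U$ on the closure of an open set $D\subset\Omega$ such that $U\ge0$ on $\partial D$. Its \emph{mass} is $\int_D\det\hess U$. For a Borel set $Z$ let $\capa Z$ be the infimum of the total mass of finite families of barriers whose sets $\{U\le-1\}$ cover $Z$.

\begin{lemma}\label{l:energy}
\begin{itemize}
\item[(i)] If $v\le0$ is smooth and psh on $\overline\Omega$ and $\det\hess v\ge f$, then $I(f)\le\int(-v)f$.
\item[(ii)] For every $K>0$ we have $I(f)\ge K\bigl(\int_Zf-K^k\capa Z\bigr)$.
\item[(iii)] Let $Z_\eta$ be the $\eta$-neighbourhood of $Z$. If $Z_{2\eta}\subset\Omega$, then $\capa Z\le(256/\eta^2)^k|Z_\eta|$.
\end{itemize}
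\end{lemma}

\begin{proof}
(i) By Lemma~\ref{l:comp}(iv), $v+\eps^{1/k}(|z|^2-R^2)\le u_{f+\eps}$, so $v\le u_f$.

(ii) Let $U$ be a barrier. Apply Lemma~\ref{l:comp}(ii) to $u_{f+\eps}$ and $KU$, and let $\eps\downarrow0$. We get that the integral of $f$ over $\{KU<u_f\}$ is at most $K^k$ times the mass of $U$. Hence the integral of $f$ over $Z\cap\{u_f>-K\}$ is at most $K^k\capa Z$. On the rest of $Z$ we have $-u_f\ge K$.

(iii) Let $z_0$ run over a maximal $\eta$-separated subset of $Z$, and use the barriers $(|z-z_0|^2-4\eta^2)/(3\eta^2)$ on $B(z_0,2\eta)$. The balls $B(z_0,\eta/2)$ are disjoint and lie in $Z_\eta$.
\end{proof}

For $k=1$ the next lemma concerns the Newtonian energy. It plays the role that energy has in Kaufman's proof \cite{Ka} of the projection theorem.

\begin{lemma}\label{l:super}
Let $\nu$ be a measure on $\Hq^k\times\Hq^k$ with a smooth compactly supported density, and let $f_q$ be the density of its image under $(a,b)\mapsto a+bq$. On every open set of $q\in\Hq$ on which $f_q$ is supported in $\Omega$, the function $q\mapsto I(f_q)$ is continuous and superharmonic.
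\end{lemma}

\begin{proof}
Put $F=f_q+\eps$ and $u=u_F$. It is enough to show that $\mathcal I(q)=\int(-u)F$ is smooth and superharmonic, since it converges to $I(f_q)$ locally uniformly as $\eps\to0$.

Let $\Lambda,M,L$ be as in Lemma~\ref{l:comp}(i). The operator $L$ is uniformly elliptic and has no zeroth order term. So by Schauder theory and the implicit function theorem, $u\in C^{2,1/2}(\overline\Omega)$ depends smoothly on $q=\sum q_\alpha e_\alpha$. Write $\partial_\alpha=\partial/\partial q_\alpha$ and $\phi_\alpha=\partial_\alpha u$. Then $\phi_\alpha=0$ on $\partial\Omega$, $L\phi_\alpha=\partial_\alpha F$ and $Lu=kF$. As $L$ is symmetric, $k\int\phi_\alpha F=\int u\,\partial_\alpha F$. Therefore $\partial_\alpha\mathcal I=-(1+\frac1k)\int u\,\partial_\alpha F$, and
\begin{equation}\label{e:lap}
\Delta_q\mathcal I=-\Bigl(1+\frac1k\Bigr)\Bigl(\sum_\alpha\int\phi_\alpha\,\partial_\alpha F+\int u\,\Delta_qF\Bigr).
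\end{equation}
In integrals with respect to $\nu$, functions of $z$ will be evaluated at $a+bq$. Put
\[
\mathcal B=\int\ip{\Lambda b}{b}\,d\nu,\qquad
\mathcal D=\sum_\alpha\int_\Omega\ip{M\nabla\phi_\alpha}{\nabla\phi_\alpha},\qquad
V=\sum_\alpha(\nabla\phi_\alpha)\bar e_\alpha .
\]
By the definition of $f_q$ we have $\int u\,\Delta_qF=8\mathcal B$. The other term of \eqref{e:lap} can be computed in two ways, from $\partial_\alpha F=L\phi_\alpha$ and from the definition of $f_q$:
\begin{equation}\label{e:two}
\sum_\alpha\int\phi_\alpha\,\partial_\alpha F=-\frac{\mathcal D}8
=\sum_\alpha\int\ip{\nabla\phi_\alpha}{be_\alpha}\,d\nu=\int\ip{V}{b}\,d\nu .
\end{equation}

We claim that $\int_\Omega\ip{MV}{V}=\mathcal D$. For $\alpha\ne\beta$ the cross term is $\int\ip{MT\nabla\phi_\alpha}{\nabla\phi_\beta}$, where $T$ is right multiplication by the imaginary unit $\bar e_\alpha e_\beta$. The matrix $MT$ is antisymmetric and its columns are divergence free. So $\dv(MT\nabla\phi_\alpha)=0$, and integration by parts shows that the cross term vanishes.

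Since $f_q\Lambda^{-1}\le M$, the claim gives $\int\ip{\Lambda^{-1}V}{V}\,d\nu\le\mathcal D$. By \eqref{e:two} and the Cauchy--Schwarz inequality, $\mathcal D/8\le(\mathcal D\mathcal B)^{1/2}$, that is, $\mathcal D/8\le8\mathcal B$. Thus \eqref{e:lap} is nonpositive.
\end{proof}

For $0<r\le\frac12$ let $\Sigma_r=\{t+t'e_1+q^\perp\in\Hq:\ |t|,|t'|\le1,\ |q^\perp|\le r\}$.

\begin{lemma}\label{l:harnack}
There is an absolute constant $c>0$ such that if $h\ge0$ is superharmonic on $B(0,4)\subset\Hq$ and $|q|\le2$, then $h(q)$ is at least $c/\log(1/r)$ times the mean of $h$ over $\Sigma_r$.
\end{lemma}

\begin{proof}
By the Riesz decomposition and Harnack's inequality, it is enough to consider the Green function $h$ of $B(0,4)$ with a pole $x$. If $|x|\ge3$, then Harnack's inequality applies in $B(0,3)$. If $|x|<3$, then $h(q)$ is bounded below, and the mean of $h\le C|x-\cdot\,|^{-2}$ over $\Sigma_r$ is at most $C\log(1/r)$.
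\end{proof}

We can now prove the discrete form of our result, in which the degree is allowed to grow with the scale.

\begin{theorem}\label{t:discrete}
For every $m$ there is a $C$ such that the following holds for all sufficiently small $\de>0$. Let $J=\log(1/\de)$, $J/\log J\le d\le J$ and $0<\la\le1$. Let $E\subset\R^m$ be a union of $N$ closed balls of radius $\de$. Let $X_1,\dots,X_{N^*}\colon\R\to\R^m$ be polynomials of degree less than $d$, bounded by $1$ on the complex disc $|t|\le3$. Suppose that the points $X_l(0)$ are $\de$-separated and that
\[
|\{t\in[-1,1]:X_l(t)\in E\}|\ge\la\qquad(l=1,\dots,N^*).
\]
Then $N^*\le(\la^{-1}\log J)^{Cd}N$.
\end{theorem}

\begin{proof}
The constants $C,c>0$ below depend only on $m$. Put
\[
s=e^{-(\log J)^2},\quad \eta=\de^2e^{-5d},\quad d'=\lceil 7J/(\log J)^2\rceil,\quad k=md,\quad k'=md',\quad k''=k-k'.
\]
Then $\eta\ge\de^7$, $s^{d'}\le\de^7$ and $d'\le d/2$. We will often use that $J^{k'}\le C^k$.

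\smallskip
\emph{Step 1: lifting the curves to lines.}
We write the elements of $\R^k$ and $\Hq^k$ as $d$ blocks of length $m$, and let real matrices with $d$ columns act on the blocks. Put $p_j=2+j/d$ for $j=1,\dots,d$. For $x\in\R^k$ let $P_x$ be the $\R^m$-valued polynomial of degree less than $d$ with $P_x(p_j)=x_j$. Lagrange's formula gives
\begin{equation}\label{e:lagr}
|P_x(t)|\le e^{4d}|x|\qquad(t\in\mathbb C,\ |t|\le2).
\end{equation}
Choose the following independently:
\begin{itemize}
\item $l$ uniformly from $\{1,\dots,N^*\}$;
\item $\beta$ uniformly from the unit ball of the $(k-m)$-dimensional space $\{\beta\in\R^k:\deg P_\beta<d-1\}$;
\item $\zeta$ uniformly from the unit ball of $\R^k$;
\item $\xi,\xi'\in\Hq^k$ with a smooth density that is supported in $B(0,\eta)$ and bounded by $2/(\omega_{4k}\eta^{4k})$.
\end{itemize}
Put
\[
a=\bigl(\de X_l(p_j)-p_j\beta_j+\zeta_je_1\bigr)_{j=1}^d+\xi,\qquad b=\beta+\xi'.
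\]
Let $\nu_l$ be the law of $(a,b)$ for a given $l$, and let $\nu$ be the average of these laws. Let $f_q$ be as in Lemma~\ref{l:super}, with $\Omega=B(0,\de^{-2})$. Then $I(f_q)$ is superharmonic on $B(0,4)$.

Let $q=t+t'e_1+q^\perp$ with $|q|\le2$. Up to an error vector of norm at most $3\eta$, the point $z=a+bq$ has the blocks
\begin{equation}\label{e:blocks}
\de X_l(p_j)+\beta_j(t-p_j+q^\perp)+(\zeta_j+t'\beta_j)e_1 .
\end{equation}
Their real parts are the values at $T=p_j$ of $\de X_l(T)+(t-T)P_\beta(T)$, a polynomial of degree less than $d$. Hence
\begin{equation}\label{e:z}
|z|\le7,\qquad|z^\perp|\le|q^\perp|+3\eta,\qquad|P_{\re z}(t)-\de X_l(t)|\le3e^{4d}\eta<\de^2/2 .
\end{equation}

\smallskip
\emph{Step 2: the energy is small at $q=0$.}
Fix $z\in\Hq^k$ and consider the event $|a-\xi-z|\le\eta$. By \eqref{e:lagr} it implies $|P_{\re z}(0)-\de X_l(0)|<\de^2/2$, so it determines $l$. It also confines $\beta$ and $\zeta$ to balls of radius $\eta$. So its probability is at most $\eta^{2k-m}/N^*$. Therefore
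\[
f_0\le\frac{2}{\omega_{4k}N^*\eta^{2k+m}},
\]
and $f_0$ is supported in $\{|z^\perp|\le\eta\}$. On this set $\det\hess\log(|z^\perp|^2+\eta^2)\ge\frac12(4\eta^2)^{-k}$ by \eqref{e:log}. Thus Lemma~\ref{l:energy}(i) applies to
\[
v=16(\omega_{4k}N^*\eta^m)^{-1/k}\log\frac{|z^\perp|^2+\eta^2}{2\de^{-4}},
\]
and it gives
\begin{equation}\label{e:upper}
I(f_0)\le CJ(\omega_{4k}N^*\eta^m)^{-1/k}.
\end{equation}

\smallskip
\emph{Step 3: the short time scale.}
Call $l$ \emph{good at $t$} if $X_l(\tau)\in E$ for at least a proportion $\la/8$ of the points $\tau\in[t-s,t+s]$. For each $l$ the mean of this proportion over $t\in[-1,1]$ is at least $\la/4$. So if $\pi(t)$ denotes the probability that $l$ is good at $t$, then
\begin{equation}\label{e:good}
\frac12\int_{-1}^1\pi(t)\,dt\ge\frac\la8 .
\end{equation}

In this step and the next one we fix $q=t+t'e_1+q^\perp\in\Sigma_s$. The first $d'$ Taylor coefficients of $P_x$ at $t$ are obtained from $x$ by a $d'\times d$ matrix of rank $d'$. Choose $d'$ columns whose minor has maximal absolute value. Write $x=(x',x'')$, where $x'$ consists of the corresponding blocks. By Cramer's rule there is a matrix $\Gamma$ with entries in $[-1,1]$ such that these Taylor coefficients depend only on
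\[
w(x)=x'+\Gamma x''.
\]
The same formula defines $w\colon\Hq^k\to\Hq^{k'}$. It has norm at most $2J$, and $w(a+bq)=w(a)+w(b)q$.

For $|\tau-t|\le s$, the value at $\tau$ of the truncated Taylor series of $P_x$ can be written as $\psi_\tau w(x)$, with a $1\times d'$ matrix $\psi_\tau$. By \eqref{e:lagr} and Cauchy's estimates,
\[
|\psi_\tau w(x)-P_x(\tau)|\le2e^{4d}s^{d'}|x|\le2\de^3|x|,\qquad|\psi_\tau|\le2e^{4d}.
\]
Testing on constant polynomials shows that $|\psi_\tau|\ge J^{-2}$. Put
\[
Z_\tau=\{w\in\Hq^{k'}:\ |w|\le14J,\ |w^\perp|\le8J\eta,\ \dist(\psi_\tau\re w,\de E)\le2\de^2\}.
\]
By \eqref{e:z}, for $(a,b)$ in the support of $\nu_l$ we have
\begin{equation}\label{e:in}
w(a+b\tilde q)\in Z_\tau\quad\text{if }\ |\tilde q|\le2,\ \re\tilde q=\tau,\ |\tilde q^\perp|\le\eta\ \text{ and }X_l(\tau)\in E.
\end{equation}
For $w$ in the $\eta$-neighbourhood of $Z_\tau$, the vector $\psi_\tau\re w$ lies in a fixed union of $N$ balls of radius $4\de^2$. So this neighbourhood has volume at most $J^{Ck'}\eta^{2k'}N\de^{2m}$. In $\Hq^{k'}$ we take energies and capacities relative to $\Omega'=B(0,\de^{-1})$. Lemma~\ref{l:energy}(iii) gives
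\[
\capa Z_\tau\le\Theta:=C^kN\de^{2m}.
\]
Define $K_0$ and $K_1$ by $K_0^{k'}\Theta=\la^2/256$ and $K_1=\la^2K_0/J^2$. They do not depend on $q$, and
\begin{equation}\label{e:K1}
K_1^{-k'}\le C^k\la^{-4k}N\de^{2m}.
\end{equation}

Let $f'$ be the density of $w(a+bq)$. Let $u=u_{f'+\eps}$ be given by Theorem~\ref{t:al} on $\Omega'$, with $\eps$ so small that $\int\det\hess u\le2$. We claim that
\begin{equation}\label{e:deep}
\nu\{u(w(a+bq))\le-2K_1\}\ge\pi(t)-\la/16 .
\end{equation}
Take a smooth $\varphi\colon\R\to[0,1]$ that is $1$ on $[-2K_1,\infty)$ and $0$ on $(-\infty,-3K_1]$, and put
\[
\mu=\frac1{N^*}\sum_{l\text{ good at }t}\varphi\bigl(u(w(a+bq))\bigr)\,\nu_l .
\]
If \eqref{e:deep} fails, then $\mu$ has mass at least $\la/16$. Let $h(\tilde q)$ be the energy of the image of $\mu$ under $(a,b)\mapsto w(a)+w(b)\tilde q$. By Lemma~\ref{l:super}, $h$ is superharmonic on $B(0,4)$.

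Let $\tilde q$ range over $t+t'e_1+s\Sigma_{\eta/s}$. By \eqref{e:in} and the definition of goodness, the mean of $\mu\{w(a+b\tilde q)\in Z_{\re\tilde q}\}$ is at least $\frac\la8\cdot\frac\la{16}$. So by Lemma~\ref{l:energy}(ii) the mean of $h$ is at least $K_0\la^2/256$. Lemma~\ref{l:harnack}, applied in the ball $B(t+t'e_1,4s)$, gives $h(q)\ge cK_0\la^2/J$. On the other hand, $h(q)\le3K_1=3K_0\la^2/J^2$ by Lemma~\ref{l:energy}(i) with $v=u$. For large $J$ this is a contradiction, which proves \eqref{e:deep}.

\smallskip
\emph{Step 4: the long time scale.}
We use $(w,z'')$ as coordinates on $\Hq^k$. This change of variables has determinant one, up to the order of the blocks. For $z''\in\Hq^{k''}$ let $Q(z'')$ be the sum of the squared distances of its quaternion coordinates from certain planes: for a coordinate in the $j$th block we take the real span of $e_1$ and $t-p_j+q^\perp$. By \eqref{e:blocks}, the point $z=a+bq$ always satisfies $Q(z'')\le(\de\sqrt d+3\eta)^2\le\de$. So by \eqref{e:z} and \eqref{e:deep}, the set
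\[
Z=\{(w,z'')\ :\ w\in\Omega',\ u(w)\le-2K_1,\ Q(z'')\le\de,\ |z''|\le7\}
\]
satisfies $\int_Zf_q\ge\pi(t)-\la/16$.

We bound its capacity by a single barrier. Fix a smooth convex nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,-2]$ and $\chi(x)=1+x$ for $x\ge-\frac12$. Put
\[
U_1=\chi(u(w)/K_1),\qquad U_2=\frac{\log(1+Q/\de)}{\log(1+1/(J\de))},\qquad U_3=\frac{|z''|^2}{400},
\]
and let $D=\Omega'\times D''$, where $D''=\{Q<1/J,\ |z''|<20\}$. Then $D\subset\Omega$. The three functions are psh and nonnegative, and at each point of $\partial D$ one of them is equal to $1$. On $Z$ their sum is at most $\frac12$. So $U=2(U_1+U_2+U_3-1)$ is a barrier with $U\le-1$ on $Z$.

The Hessian of $U$ is block diagonal. Since $U_1=1+u/K_1$ near $\partial\Omega'$, Lemma~\ref{l:comp}(iii) gives $\int_{\Omega'}\det\hess U_1\le2K_1^{-k'}$. On $D''$ we have
\[
\hess(U_2+U_3)\le\frac2{J(Q+\de)}\,\Id
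\]
by \eqref{e:log}. Splitting $\Hq^{k''}$ into the kernel of $Q$ and its orthogonal complement, we get
\begin{align*}
\int_{D''}\det\hess(U_2+U_3)
&\le\Bigl(\frac2J\Bigr)^{k''}20^{2k''}\omega_{2k''}\int_{y\in\R^{2k''},\,|y|<1}\frac{dy}{(|y|^2+\de)^{k''}}\\
&\le\Bigl(\frac{800}J\Bigr)^{k''}\omega_{2k''}^2\,k''\log(1+1/\de).
\end{align*}
From $\omega_{2l}=\pi^l/l!$ we have $\omega_{2k''}^2\le4^{k''}\omega_{4k''}\le4^k(2k)^{2k'}\omega_{4k}$. Together with \eqref{e:K1} and $J^{k'}\le C^k$, this yields
\[
\capa Z\le\Theta':=C^kJ^{-k}\la^{-4k}\omega_{4k}N\de^{2m}.
\]
Define $K$ by $K^k\Theta'=\la/32$. By Lemma~\ref{l:energy}(ii),
\begin{equation}\label{e:lower}
I(f_q)\ge K\bigl(\pi(\re q)-3\la/32\bigr)\qquad(q\in\Sigma_s).
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
By \eqref{e:good} and \eqref{e:lower}, the mean of $I(f_q)$ over $\Sigma_s$ is at least $K\la/32$. Lemma~\ref{l:harnack} gives $I(f_0)\ge cK\la/(\log J)^2$. We compare this with \eqref{e:upper} and take $k$th powers. The factors $J^k$ and $\omega_{4k}$ cancel, and we obtain
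\[
N^*\eta^m\le\bigl(C(\log J)^2\la^{-6}\bigr)^kN\de^{2m}.
\]
As $k=md$ and $\de^2/\eta=e^{5d}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}(i)]
Fix $\sigma'>\sigma$. For each $x\in B$ choose a curve $\gamma_x$ of the collection through $x$, given by a tuple $g$. We make an affine change of the parameter and divide $g$ by a constant times a power of $t$. In this way we arrange that $g(0)=(1,x)$ and that $\gamma_x^{-1}(A)\cap[-1,1]$ has positive outer measure. The hyper-order does not increase. Let $B_j$ be the set of those $x$ for which this outer measure is at least $1/j$, $M_g(3)\le j$, and $M_g(r)\le\exp\exp(r^{\sigma'})$ for all $r\ge j$. Then $B=\bigcup_jB_j$, so we may fix $j$.

We claim that the following holds for all sufficiently small $\de$, with $J=\log(1/\de)$.
\begin{itemize}
\item[($*$)] If $F\subset\R^n$ is a union of $N$ balls of radius $\de$, then the set of those $x\in B_j$ for which $|\gamma_x^{-1}(F)\cap[-1,1]|\ge(\log J)^{-3}$ can be covered by $\de^{-C_n\sigma'}N$ balls of radius $\de$.
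\end{itemize}
Put $r=(\log J)^{1/\sigma'}$ and $d=\lceil3\sigma'J/\log\log J\rceil$. Then $M_g(r)\le1/\de$. So on the disc $|t|\le3$, the Taylor polynomial $\tilde g$ of $g$ of degree $d-1$ differs from $g$ by at most $2\de^{-1}(3/r)^d\le\de$. Consider the polynomials $X=\theta\tilde g/(2j)$ with $\theta\in[\frac12,1]$. They are bounded by $1$ on this disc. If $t\in[-1,1]$ and $\gamma_x(t)\in F$, then $X(t)$ is within $\de$ of
\[
\{\kappa(1,y):\kappa\in\R,\ y\in F\}\cap B(0,1),
\]
apart from the finitely many zeros of $g_0$. The $\de$-neighbourhood of this set is covered by $CN/\de$ balls of radius $\de$.

Suppose that the set in ($*$) contains $N_1$ points that are $\de$-separated. The map $(\theta,x)\mapsto X(0)=\theta(1,x)/(2j)$ has a Lipschitz inverse. So among the values $X(0)$ there are $c_jN_1/\de$ that are $\de$-separated, where $c_j>0$ depends only on $j$ and $n$. Theorem~\ref{t:discrete} with $m=n+1$ gives
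\[
c_jN_1\le C(\log J)^{4Cd}N,
\]
where $C$ depends only on $n$. Since $d\log\log J\le4\sigma'J$, this proves ($*$).

Now let $\alpha>\hdim A$ and $\eps>0$, and put $\de_l=\exp(-(1+\eps)^l)$. Take an efficient cover of $A$ by small balls and round each radius up to the nearest $\de_l$. For any $l_0$ we obtain a cover $A\subset\bigcup_{l\ge l_0}F_l$, where $F_l$ is a union of at most $\de_l^{-\alpha(1+\eps)}$ balls of radius $\de_l$. Let $l_0$ be large. For every $x\in B_j$ there is an $l\ge l_0$ with
\[
|\gamma_x^{-1}(F_l)\cap[-1,1]|\ge\frac1{jl^2}\ge\bigl(\log\log(1/\de_l)\bigr)^{-3}.
\]
By ($*$), $B_j$ has a cover that uses at most $\de_l^{-\alpha(1+\eps)-C_n\sigma'}$ balls of radius $\de_l$ for each $l\ge l_0$. Hence $\hdim B_j\le\alpha(1+\eps)+C_n\sigma'$.

Finally, let $\alpha>\pdim A$. Then $A$ is covered by countably many bounded sets $A_i$ of upper Minkowski dimension less than $\alpha$. So $B_j$ is the union of the countably many sets
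\[
\{x\in B_j:\ \gamma_x^{-1}(A_i)\cap[-1,1]\text{ has outer measure at least }1/i'\}\qquad(i,i'\ge1).
\]
By ($*$), each of them has upper Minkowski dimension at most $\alpha+C_n\sigma'$. Hence $\pdim B_j\le\alpha+C_n\sigma'$. Letting $\alpha$, $\eps$ and $\sigma'$ decrease completes the proof.
\end{proof}

\section{Concluding remarks}\label{examples}

The following construction proves Theorem~\ref{t:sharp}(ii). Taking products with $\R^{n-2}$ gives examples in every $\R^n$.

\begin{example}
Put $c=\sigma/4$ and
\[
j_l=\lfloor(1+c)^l\rfloor,\qquad d_l=\lceil(j_{l+1}-j_l)/\log_2l\rceil .
\]
Let $t_l$ be the fractional part of $1+\frac12+\dots+\frac1l$. We use only $l\ge l_0$, where $l_0$ is so large that $j_{l+1}>j_l$, $d_{l+1}\ge(1+\frac c2)d_l$ and $d_l\le2cj_l/\log_2l$. For $j_l\le j<j_{l+1}$ let $a_j(t)=2^{-j}(t-t_l)^{d_l}$. Our functions are the sums
\[
\sum_{j\ge j_{l_0}}\epsilon_ja_j(t)\qquad(\epsilon_j\in\{0,1\}).
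\]

For $|t|\le r$, the terms of the $l$th block contribute at most $2^{1-j_l}(r+1)^{d_l}$. This is at most $2^{1-j_l/2}$ once $l\ge(r+1)^\sigma$. The earlier blocks contribute at most $\exp\exp(O(r^\sigma))$ in total. So the sums are entire, of hyper-order at most $\sigma$.

If $t\ge2$ and $(t-1)^{1+c/2}\ge t$, then $2^ja_j(t)$ is at least $1$ and is nondecreasing in $j$. Thus $a_j(t)\le\sum_{i>j}a_i(t)$, and by the greedy algorithm the values of our functions at $t$ fill the interval $[0,\sum_ja_j(t)]$. So the union of the graphs contains a half-strip.

If $t\in[0,1]$ and $|t-t_l|\le1/l$, then
\[
\sum_{j\ge j_l}|a_j(t)|\le2^{1-j_l}l^{-d_l}+2^{1-j_{l+1}}\le4\cdot2^{-j_{l+1}}.
\]
There are at most $2^{j_l}$ partial sums over $j<j_l$, and they are uniformly Lipschitz on $[0,1]$. So the part of the graphs above these $t$ is covered by $O(2^{j_l+j_{l+1}})$ squares of side $2^{-j_{l+1}}$. Every $t\in[0,1]$ satisfies $|t-t_l|\le1/l$ for infinitely many $l$. Therefore the union of the graphs over $[0,1]$ has Hausdorff dimension at most
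\[
1+\frac1{1+c}=2-\frac\sigma{4+\sigma}.
\]
\end{example}

Theorem~\ref{t:main} extends to surfaces of any dimension. Let $g$ be a tuple of real entire functions of $p$ variables, of hyper-order zero, and replace arcs by images of nonempty open subsets of $\R^p$. Every point of $\R^p$ lies on a line that meets the open set, so the theorem applies to the restrictions of $g$ to these lines. In particular it holds for spherical caps and the full spheres.

Keleti \cite{Ke} asked whether extending segments of length bounded below, within a bounded region, can increase Minkowski dimension. Theorem~\ref{t:discrete} with $d=\lceil J/\log J\rceil$ shows that the $\de$-covering number grows only by a factor $\de^{-o(1)}$. So neither the upper nor the lower Minkowski dimension changes. This fact can also be derived from the Kakeya maximal estimate.

Two questions remain. The example above uses covers at many different scales, and we do not know whether the packing dimension part of Theorem~\ref{t:main} holds for all entire curves. Also, algebraic curves of genus at least two have no nonconstant meromorphic parametrization by $\mathbb C$, so our theorems do not apply to them. We expect that extending arcs of such curves in $\R^n$ does not change the dimension either, but we cannot prove it.

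\end{document}
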